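# Frequent Points for Random Walks on Planar Percolation Clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the sites that are visited unusually often by simple random walk on the infinite cluster of supercritical bond percolation in $\mathbb Z^2$. For every $p>1/2$ we prove that the number of visits to the most visited site by time $n$, divided by $(\log n)^2$, converges almost surely, and we find the growth exponent of the set of frequent points. The limit has two phases. For $p$ very close to 1 it is the Erdős–Taylor constant of the homogenized medium. For $0.8\le p\le 0.99999$ it is strictly larger, and the most visited site lies deep inside a trap. The maximum of the Gaussian free field on the cluster has the same two phases. The main step is to show that the resistance of a trap has an exact exponential rate of decay.

## 1. Introduction

Let $L_n^*$ be the largest number of visits made to one site during the first $n$ steps of a random walk. For simple random walk in $\mathbb Z^2$, Erdős and Taylor [10] conjectured, and Dembo, Peres, Rosen and Zeitouni [9] proved, that
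$$\lim_{n\to\infty}\frac{L_n^*}{(\log n)^2}=\frac1\pi\qquad\text{a.s.}\tag{1.1}$$
Bass and Rosen [2] extended (1.1), and the count of frequent points, to symmetric walks with unbounded jumps. Jego [13] reduced their hypotheses to symmetry and finite variance, and also treated isoradial graphs. Finer results for simple random walk and Brownian motion are in [14, 19]. In all these cases the constant can be read off from the large-scale behavior of the Green's function.

Here we treat the standard example of a walk in a disordered medium. Its scaling limit is still Brownian motion [4, 17], but the large-scale Green's function no longer determines the answer.

Let $\mathbb P$ be the law of bond percolation on $\mathbb Z^2$ with parameter $p\in(1/2,1)$. Put $q=1-p$ and let $\mathcal C$ be the infinite cluster. Let $X_n$ be simple random walk on $\mathcal C$, with law $P^x$ when started at $x$, and let $L_n^y$ be its number of visits to $y$ up to step $n$. "Almost surely" will mean for $\mathbb P$-almost every configuration, every $x\in\mathcal C$, and $P^x$-almost every path.

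Dario and Gu [7] showed that the potential kernel of $\mathcal C$, normalized as in Section 2, satisfies
$$a(x,y)=g\log|x-y|+\rho(y)+o(1),\qquad |x|\to\infty.\tag{1.2}$$
The constant $g=g(p)$ is deterministic; for the full lattice it is $1/2\pi$. The term $\rho(y)$ is random. It is the excess resistance between $y$ and the bulk of the cluster, and we call it the *depth* of $y$.

**Theorem 1.1.** *For every $p\in(1/2,1)$ the limit*
$$\alpha=\alpha(p)=-\lim_{s\to\infty}\frac1s\log\mathbb P\big(0\in\mathcal C,\ \rho(0)\ge s\big)\tag{1.3}$$
*exists, and $0<\alpha<\infty$.*

Set
$$\lambda_*=\max_{b\ge0}\,(g+b)(2-\alpha b)=\begin{cases}2g,&\alpha g\ge2,\\[2pt] \dfrac{(2+\alpha g)^2}{4\alpha},&\alpha g<2.\end{cases}\tag{1.4}$$
Note that $\lambda_*>2g$ in the second case.

**Theorem 1.2.** *For every $p\in(1/2,1)$,*
$$\lim_{n\to\infty}\frac{L_n^*}{(\log n)^2}=\lambda_*\qquad\text{a.s.}\tag{1.5}$$
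*If $V_n$ is any most visited site at time $n$, then*
$$\lim_{n\to\infty}\frac{\rho(V_n)}{\log n}=\frac{(2-\alpha g)^+}{4\alpha}\qquad\text{a.s.}\tag{1.6}$$

To count frequent points, let $\Theta_n(\lambda)=\{y:L_n^y\ge\lambda(\log n)^2\}$ and
$$F(\lambda)=\max_{b\ge0}\Big\{2-\alpha b-\frac{\lambda}{g+b}\Big\}=\begin{cases}2-\lambda/g,&\lambda\le\alpha g^2,\\ 2+\alpha g-2\sqrt{\alpha\lambda},&\lambda\ge\alpha g^2.\end{cases}\tag{1.7}$$
The function $F$ is continuous and decreasing, and it vanishes at $\lambda_*$.

**Theorem 1.3.** *For every $p\in(1/2,1)$ and $0<\lambda<\lambda_*$,*
$$\lim_{n\to\infty}\frac{\log|\Theta_n(\lambda)|}{\log n}=\frac{F(\lambda)}2\qquad\text{a.s.}\tag{1.8}$$

Both cases of (1.4) occur.

**Theorem 1.4.** *If $p$ is sufficiently close to 1, then $\alpha g>2$. If $0.8\le p\le0.99999$, then $\alpha g<2$.*

Thus deleting one edge in a hundred thousand is enough to destroy the homogenized form of the Erdős–Taylor law. We do not determine which case holds for $p<0.8$, nor whether there is only one transition.

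The same constant governs the Gaussian free field. Let $\phi^R$ be the centered Gaussian field whose covariance is the Green's function of $\mathcal C$ in the disc of radius $R$ about 0.

**Corollary 1.5.** *For every $p\in(1/2,1)$ and almost every configuration with $0\in\mathcal C$, $\max\phi^R/\log R\to\sqrt{2\lambda_*}$ in probability.*

Schweiger and Zeitouni [20] proved that, for $p$ close enough to 1, the maximum of this field in a square of side $R$ converges in law after centering by $\sqrt g\,(2\log R-\frac34\log\log R)$. The expected maximum is monotone in the domain, so the first order is the same for squares and discs. Corollary 1.5 and Theorem 1.4 therefore show that their theorem cannot extend to all $p>1/2$: even its leading term changes.

It was known that the largest resistance in a box is of logarithmic order [1]; see also [5]. The difficulty in Theorem 1.1 is the existence of the limit. A trap may be a labyrinth whose corridors share their walls and whose deepest point cannot be reached from outside. Two traps therefore cannot simply be joined in series. A similar obstruction to subadditivity arises for self-attracting walks [12]. For the related upper tail of the chemical distance, a rate function was obtained in [8] in dimensions three and higher.

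Our method is to cut a trap into pieces along a set of negligible length. This is possible because the macroscopic walls of the trap form a rectifiable set. We then stack many copies of a piece and rewire all their corridors in series, changing only edges near the boundary.

For the lower bound on local times we follow Jego [13] in using Eisenbaum's isomorphism. The truncation by harmonic averages goes back to [6], and we use it in the size-biased form of [3]. The improvement of a small probability by restarting the walk is taken from [9, 13].

Section 2 collects preliminaries. Section 3 proves Theorem 1.1, subject to a decoupling lemma. The upper bounds are in Section 4. The lower bounds are in Section 5, subject to a second moment estimate. Sections 6 and 7 supply these two missing statements, and Section 8 proves Theorem 1.4. An appendix contains two auxiliary lemmas.

## 2. Random Walk and Percolation Preliminaries

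Let $D(x,r)=\{z\in\mathbb Z^2:|z-x|<r\}$, and let $T_R$ be the exit time from $D(0,R)$. We write $x\sim z$ if $x$ and $z$ are joined by an open edge. Each open edge is a unit resistor. We use the principles of Thomson, Dirichlet and Rayleigh, and the triangle inequality for effective resistance; see [15]. Unless stated otherwise, $c$, $C$ and the constants in $O(1)$ depend only on $p$.

The following is the two-dimensional case of [7, Theorem 2]. For $y\in\mathcal C$, let $a(\cdot,y)$ be the function of sublinear growth on $\mathcal C$ with
$$a(y,y)=0,\qquad \sum_{z\sim x}\big(a(z,y)-a(x,y)\big)=\mathbf 1_{\{x=y\}}.$$
Then (1.2) holds, and there are random variables $M(y)\ge1$ with $\mathbb P(M(y)>t)\le Ce^{-ct^c}$ such that
$$\big|a(x,y)-g\log|x-y|-\rho(y)\big|\le C\qquad\text{for }|x-y|\ge M(y).\tag{2.1}$$
We fix an integer $K\ge3$ with
$$\mathbb P\big(M(y)>t^{K-1}\big)\le Ce^{-t^2},\qquad t\ge1.\tag{2.2}$$

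For a finite set $D$, let $G_D(x,y)$ be the expected number of visits to $y$ before the exit time $\tau$ from $D$, divided by $\deg y$. This function is symmetric, and $G_D(y,y)$ is the resistance between $y$ and $D^c$. Optional stopping gives $G_D(x,y)=E^xa(X_\tau,y)-a(x,y)$. Hence
$$G_{D(y,r)}(y,y)=g\log r+\rho(y)+O(1),\qquad r\ge M(y).\tag{2.3}$$
Similarly, if $D=D(x_0,R)$, $|y-x_0|<R/2$ and $M(y)\le R/2$, then
$$G_D(y,y)=g\log R+\rho(y)+O(1),\tag{2.4}$$
$$G_D(x,y)=g\log\frac R{|x-y|}+O(1),\qquad x\in D,\ |x-y|\ge M(y).\tag{2.5}$$

We need three standard facts about percolation with $p>1/2$; see [11, Chapters 6, 8 and 11]. First, a vertex on the boundary of a half-plane is joined to infinity within that half-plane with positive probability. Second,
$$\mathbb P\big(0\leftrightarrow D(0,r)^c,\ 0\notin\mathcal C\big)\le Ce^{-cr}.\tag{2.6}$$
Third, call two unit squares adjacent if they share a closed edge. The cluster $W$ of a given square satisfies
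$$\mathbb P(|W|\ge n)\le Ce^{-\zeta n}\tag{2.7}$$
for some $\zeta=\zeta(p)>0$. For $q<1/16$, counting trees shows that we may take $\zeta=\log(1/(16q))$.

For $s\ge2$ put $m=s^K$. Let $\mathbb G_s$ be the planar graph obtained from $\mathbb Z^2$ by identifying $D(0,m)^c$ to one vertex $\partial$ and deleting loops. Its faces are the unit squares with a corner in $D(0,m)$. Write $\mathcal R$ for effective resistance in the open subgraph of $\mathbb G_s$.

A *wall* is a cluster of faces of $\mathbb G_s$ under the adjacency above; it may be a single face. A wall $W$ is *large* if $|W|\ge s^{1/4}$. Let $\Sigma$ be the total size of the large walls.

**Lemma 2.1.** *For fixed $\Lambda>0$, $\mathbb P(\Sigma\ge\Lambda s)\le e^{-\zeta\Lambda s+o(s)}$ as $s\to\infty$.*

**Proof of Lemma 2.1:** On this event there are $j=O(s^{3/4})$ distinct walls of sizes at least $n_1,\dots,n_j$, where $\sum n_i=\lceil\Lambda s\rceil$. There are $e^{o(s)}$ ways to choose $j$, the $n_i$, and one face in each wall. For each choice apply the BK inequality and (2.7). ∎

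An edge *borders* a wall if it is a side of one of its faces. A path, open or not, *touches* a wall if it contains an edge bordering it.

**Lemma 2.2.** *Suppose $x$ and $y$ are joined by an open path in $\mathbb G_s$. Let $\gamma$ be any random path from $x$ to $y$ in $\mathbb G_s$. Then*
$$\mathcal R(x,y)\le8\sum_W|W|\,P(\gamma\text{ touches }W)^2.\tag{2.8}$$
*If all open edges bordering certain walls are given resistance zero, those walls may be omitted from the sum.*

**Proof of Lemma 2.2:** Let $\gamma_0$ be an open path from $x$ to $y$. Modulo 2, $\gamma+\gamma_0$ is the boundary of a set $f$ of faces. Let $f'$ be the part of $f$ in the walls touched by $\gamma$, and let $\gamma'$ be the sum modulo 2 of $\gamma$ and the boundary of $f'$.

Both faces of a closed edge lie in one wall. If that wall is touched, $\gamma'$ agrees with $\gamma_0$ on the edge. If it is not touched, the edge belongs neither to $\gamma$ nor to the boundary of $f'$. So $\gamma'$ consists of open edges, each bordering a touched wall, and it contains a simple path from $x$ to $y$.

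Average the unit flows along these paths and apply Thomson's principle. An edge borders at most two walls, and at most $4|W|$ edges border $W$. This gives both assertions. ∎

We will use paths for which, with some constant $C_1$,
$$P(\gamma\text{ comes within distance }d\text{ of }z)\le\frac{C_1d}{1+\operatorname{dist}(z,\{x,y\})},\qquad d\ge1,\ z\in\mathbb R^2.\tag{2.9}$$
If $y=\partial$, the distance is to $x$ alone. Apply (2.9) with $d=s^{1/4}+2$ at the center of each face. This shows that the walls that are not large contribute $O(s^{1/2}\log s)$ to (2.8). A path that follows a ray from 0 in a uniform direction satisfies (2.9). Therefore
$$\mathcal R(0,\partial)\le8\Sigma+O(s^{1/2}\log s)\qquad\text{whenever }\mathcal R(0,\partial)<\infty.\tag{2.10}$$

## 3. Resistance estimates

Let
$$E_s=\{s\le\mathcal R(0,\partial)<\infty\},\qquad E_s'=E_s\cap\{\deg0=4\}.$$
In this section we *define*
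$$\alpha=\limsup_{s\to\infty}\Big(-\frac1s\log\mathbb P(E_s')\Big),\tag{3.1}$$
and we prove that this is the limit in (1.3). By (2.10) and Lemma 2.1, $\alpha\ge\zeta/8$.

A *tube* of width $w\ge2$ and thickness $t\ge2$ is a set
$$U=\{(x_1,x_2)\in\mathbb Z^2:\ i\le x_1<i+w,\ \ u(x_1)\le x_2<u(x_1)+t\},$$
where $u(x)=\lfloor a_1x+a_2\rfloor$ and $|a_1|\le1$, or the image of such a set under exchange of the coordinates. Rectangles are tubes. The *ends* of $U$ are its first and last columns. Its *rim* consists of the top and bottom vertices of its columns. Its *boundary* is the union of the ends and the rim. Every vertex of $U$ with a neighbor outside $U$ is in the boundary.

A *component* of $U$ is a connected component $\mathfrak c$ of the open subgraph induced on $U$. Let $r(\mathfrak c)$ be the largest resistance, within $\mathfrak c$, between two boundary vertices of $U$ that belong to $\mathfrak c$. Put $r(\mathfrak c)=0$ if there are fewer than two. Define
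$$A_U=\sum_{\mathfrak c}r(\mathfrak c),\qquad B_U=\sum_{\mathfrak c\text{ disjoint from the rim}}r(\mathfrak c).$$
Both variables depend only on the edges inside $U$.

Let $U_j$ be obtained from $U$ by adding $j$ columns at each end, and $3j$ vertices at the top and bottom of every column. Put $U^+=U_{10}$. Fix two vertices $z,z'$ at distance 5 from each other in the middle of the first column of $U^+$.

**Lemma 3.1 (Rewiring Lemma).** *Given the configuration inside $U$, one can choose the states of the other $O(w+t)$ edges of $U^+$ so that $z$ and $z'$ lie in one component of $U^+$, this component contains no other boundary vertex of $U^+$, and the resistance between $z$ and $z'$ in it is at least $A_U$.*

**Proof of Lemma 3.1:** We may assume $A_U>0$. Each set $U_j\setminus U_{j-1}$ contains a circuit surrounding $U_{j-1}$, made of two vertical segments and two staircases. From each boundary vertex of $U$ draw an outward *leg*: horizontal if the vertex is in an end, and vertical otherwise. The legs are disjoint, and they cross all the circuits in the same cyclic order.

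In each component with $r(\mathfrak c)>0$ choose two boundary vertices attaining $r(\mathfrak c)$. Number these *terminals* $z_1,\dots,z_{2l}$ in cyclic order. The components give one perfect matching of the terminals. We construct a second matching, by *arcs*, whose union with the first is a single cycle.

Start with the arcs $z_1z_2,\ z_3z_4,\dots,z_{2l-1}z_{2l}$. For $i=1,\dots,l-1$ in turn, consider the current arc $z_jz_{2i}$ and the arc $z_{2i+1}z_{2i+2}$. If they lie on different cycles, replace them by $z_{2i}z_{2i+1}$ and $z_jz_{2i+2}$. This merges the two cycles. After step $i$ the terminals $z_1,\dots,z_{2i+2}$ lie on one cycle, so at the end there is only one cycle.

Every arc now either joins consecutive terminals, or spans an interval whose interior terminals are matched consecutively. The intervals of the second kind are disjoint. Draw the arcs of the first kind along the legs and the first circuit. Draw those of the second kind along the legs and the second circuit. The resulting wires are vertex-disjoint.

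Delete the wire at $z_1$. Its two terminals are not interior to the interval of any other arc, so their legs extend freely to the third circuit. From there lead them to $z$ and $z'$ by disjoint paths in $U_9\setminus U_2$, followed by one last edge each.

Open the edges of the wires, and close all other edges of $U^+$ that are not inside $U$. The chosen components are now in series between $z$ and $z'$. ∎

**Lemma 3.2.** *We have $\alpha<\infty$, and for every tube $U$ and every $r\ge0$,*
$$\mathbb P(B_U\ge r)\le e^{-\alpha r+Ct},\qquad\mathbb P(A_U\ge r)\le e^{-\alpha r+C(w+t)}.\tag{3.2}$$

**Proof of Lemma 3.2:** Fix $U$ and $r>0$, and let $k=\lceil s/r\rceil$. Stack $k$ vertical translates of $U$ to form a tube $U'$ of width $w$ and thickness $kt$. A component of one translate that avoids its rim is also a component of $U'$. Hence
$$\mathbb P(A_{U'}\ge s)\ge\mathbb P(B_U\ge r)^k.$$

Apply Lemma 3.1 to $U'$. Given the configuration inside $U'$, the prescribed states have probability at least $e^{-C(w+kt)}$. Let $y=z-(2,0)$. Open the four edges at $y$ and the edge from $z$ to $z-(1,0)$, and close the other edges at the four neighbors of $y$. Open the horizontal segment from $z'$ to $z'-(5,0)$. Finally, require $z'-(5,0)$ to be joined to infinity in the half-plane to its left. These further conditions are independent of the earlier ones, and have probability at least $c$.

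The construction has diameter $O(s)$, which is less than $m$ for large $s$. So the translate of $E_s'$ to $y$ occurs, and
$$\mathbb P(E'_s)\ge c\,e^{-C(w+kt)}\,\mathbb P(B_U\ge r)^k.$$
Letting $s\to\infty$ gives $\alpha r\le Ct-\log\mathbb P(B_U\ge r)$. This proves that $\alpha$ is finite, and it is the first bound in (3.2).

By Lemma 3.1, $\mathbb P(B_{U^+}\ge r)\ge e^{-C(w+t)}\mathbb P(A_U\ge r)$. The second bound follows. ∎

The next lemma is deterministic. It is proved in Section 7.

**Lemma 3.3 (Decoupling Lemma).** *Let $\Lambda\ge1$ and $\varepsilon>0$. For all large $s$ and every configuration in $E_s\cap\{\Sigma\le\Lambda s\}$, there are at most $\log s$ disjoint tubes $U(i)\subset D(0,m)$ with the following property. For each $i$ one can choose*
$$(Z_i,c_i)=(A_{U(i)},\,w_i+t_i)\quad\text{or}\quad(Z_i,c_i)=(B_{U(i)},\,t_i)$$
*so that*
$$\sum_iZ_i\ge(1-\varepsilon)s,\qquad\sum_ic_i\le\varepsilon s.\tag{3.3}$$

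We call $c_i$ the *cost* of the tube.

**Proof of Theorem 1.1:** The number of tubes in $D(0,m)$ is polynomial in $m$. Indeed, the function $u$ is determined by the position of $(a_1,a_2)$ relative to $O(m^2)$ lines.

If (3.3) holds, there are integers $0\le r_i\le s$ with $Z_i\ge r_i$ and $\sum r_i\ge(1-\varepsilon)s-\log s-1$. There are $e^{O(\log^2s)}$ choices of the tubes, their types and these integers. For each choice the $Z_i$ are independent. By Lemmas 2.1, 3.2 and 3.3,
$$\mathbb P(E_s)\le e^{-\zeta\Lambda s+o(s)}+e^{-\alpha(1-\varepsilon)s+C\varepsilon s+o(s)}.$$
Take $\Lambda>\alpha/\zeta$ and let $\varepsilon\to0$. Since $E'_s\subset E_s$, this and (3.1) give
$$\mathbb P(E_s)=e^{-\alpha s+o(s)},\qquad\mathbb P(E_s')=e^{-\alpha s+o(s)}.\tag{3.4}$$

By (2.2), (2.3) and (2.6), the following holds outside an event of probability at most $Ce^{-cs^2}$: $\mathcal R(0,\partial)$ is finite exactly when $0\in\mathcal C$, and in that case
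$$\mathcal R(0,\partial)=\rho(0)+gK\log s+O(1).$$
So (3.4) implies (1.3). ∎

## 4. Local time estimates and upper bounds

By translation invariance we may assume that the walk starts at $0\in\mathcal C$. From now on $R$ is a large integer and $N=\log R$.

**Lemma 4.1.** *Fix $b>0$. For almost every configuration the following hold for all large $R$.*

1. *Every $y\in\mathcal C\cap D(0,R^3)$ has $M(y)\le N^{K-1}$ and $-C\log N\le\rho(y)\le CN$.*
2. *At most $R^{2-\alpha b+o(1)}$ points of $\mathcal C\cap D(0,R)$ have $\rho(y)\ge bN$.*
3. *If $\alpha b/2<\kappa<1$ is fixed, every disc $D(z,R^\kappa)$ with $z\in D(0,2R^2)$ contains a point $y\in\mathcal C$ with $\deg y=4$ and $\rho(y)\ge bN-C\log N$.*

**Proof of Lemma 4.1:** The upper bounds in (1) follow from (2.2), (1.3) and Borel–Cantelli. The lower bound follows from (2.3), whose left side is positive.

For (2), use (1.3), Markov's inequality and Borel–Cantelli along powers of 2. For other $R$, compare with the next power of 2 and a slightly smaller $b$.

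For (3), take $s=bN$. Each disc contains $R^{2\kappa-o(1)}$ points at which the translates of $E_s'$ are independent. By (3.4) each of these events has probability $R^{-\alpha b+o(1)}$. So, almost surely for large $R$, one of them occurs in every disc. By (2.6) and Borel–Cantelli, the corresponding point is in $\mathcal C$. Its depth is bounded below by (1) and (2.3). ∎

Write $G=G_{D(0,R)}$. For $y\in D(0,R)$,
$$G(y,y)\le G_{D(y,2R)}(y,y)\le gN+\rho(y)+O(1).$$
Divide the possible values of $\rho(y)/N$ into finitely many short intervals, treating negative values as 0, and apply Lemma 4.1. This gives, for each $\lambda>0$,
$$\sum_{y\in\mathcal C\cap D(0,R)}\exp\Big(-\frac{\lambda N^2}{G(y,y)}\Big)\le R^{F(\lambda)+o(1)}.\tag{4.1}$$
Given that $y$ is hit, $L^y_{T_R}$ is geometric with mean $G(y,y)\deg y\le4G(y,y)$. Therefore
$$P^0\big(L^y_{T_R}\ge4\lambda N^2\big)\le e\cdot\exp\Big(-\frac{\lambda N^2}{G(y,y)}\Big).\tag{4.2}$$

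Let $\Psi_R(\lambda)=\{y:L^y_{T_R}\ge4\lambda N^2\}$. Apply Markov's inequality and Borel–Cantelli along powers of 2, and then use monotonicity in $R$ and continuity of $F$. We obtain
$$\limsup_{R\to\infty}\frac{\log|\Psi_R(\lambda)|}{\log R}\le F(\lambda)\qquad\text{a.s.}\tag{4.3}$$
In particular, if $\lambda>\lambda_*$ then $\Psi_R(\lambda)$ is empty for all large $R$.

## 5. Lower bounds for probabilities

Let $D=D(x_0,R)$. We run the walk in continuous time, with jump rate 1 across each open edge. Let $\ell_y$ be the total time spent at $y$ before leaving $D$.

**Proposition 5.1.** *Let $0<\lambda<\lambda_*$ and $\varepsilon>0$. For almost every configuration, all large $R$ and all $x_0\in\mathcal C\cap D(0,R^2)$,*
$$P^{x_0}\Big(\big|\{y:\deg y=4,\ \ell_y\ge\lambda N^2\}\big|\ge R^{F(\lambda)-\varepsilon}\Big)\ge R^{-\varepsilon}.$$

We begin with the choice of candidate points. Since $F(\lambda)>0$, we can fix $b>0$, $\kappa\in(\alpha b/2,1)$ and $\mu>\lambda/(g+b)$ with
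$$2-2\kappa-\mu>\max\{0,\ F(\lambda)-\varepsilon/2\}.\tag{5.1}$$
In particular $\mu<2$. In this section and the next, constants may also depend on $b,\kappa,\mu$.

By (2.5) there is $c_0\in(0,1/40)$ such that $G_D(x_0,y)\ge1$ whenever $N^K\le|y-x_0|\le2c_0R$. For each $z\in4\lceil R^\kappa\rceil\mathbb Z^2$ with $c_0R/2\le|z-x_0|\le c_0R$, choose a point of $D(z,R^\kappa)$ as in Lemma 4.1(3). Let $S$ be the set of these points. It is $2R^\kappa$-separated, and $|S|$ is of order $R^{2-2\kappa}$. Put $\sigma_y^2=G_D(y,y)$. By (2.4),
$$(g+b-o(1))N\le\sigma_y^2\le CN,\qquad y\in S.\tag{5.2}$$

Let $\phi$ be the centered Gaussian field on $\mathcal C\cap D$ with covariance $G_D$. Eisenbaum's isomorphism [16, Theorem 8.1.1] states that, for $\phi$ independent of the walk and $f$ bounded and measurable,
$$E^{x_0}E\,f\big(\ell+\tfrac12(\phi+1)^2\big)=E\big[(1+\phi_{x_0})\,f\big(\tfrac12(\phi+1)^2\big)\big].$$
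The variance of $\phi_{x_0}$ is at most $CN$. Hence, for every increasing set $\mathcal A$,
$$P^{x_0}(\ell\in\mathcal A)\le2N^2\,P\big(\tfrac12(\phi+1)^2\in\mathcal A\big)+e^{-cN^3}.\tag{5.3}$$

Set
$$\psi_y=\phi_y/\sigma_y,\qquad h=\sqrt{2\mu N}-1,\qquad\mathfrak m=R^{2-2\kappa-\mu},\qquad\widetilde Z=|\{z\in S:|\psi_z|\ge h\}|.$$
The following lemma is proved in Section 6.

**Lemma 5.2.** *For each $\eta>0$ there is $\delta>0$ such that, for large $R$ and uniformly in $x_0$ and $y\in S$,*
$$P\big(|\psi_y|\ge h,\ \widetilde Z\ge\mathfrak mR^\eta\big)\le R^{-\mu-\delta}.$$

**Proof of Proposition 5.1:** Let $Z$ be the number of $y\in S$ with $\ell_y\ge\mu N\sigma_y^2$. By (5.2), each such point has $\ell_y\ge\lambda N^2$. Given that $y$ is hit, $\ell_y$ is exponential with mean $\sigma_y^2$. So
$$E^{x_0}Z=\sum_{y\in S}\frac{G_D(x_0,y)}{\sigma_y^2}\,R^{-\mu}\ge\frac{c\,\mathfrak m}N.$$

The event $\{\ell_y\ge\mu N\sigma_y^2,\ Z\ge\mathfrak mR^\eta\}$ is increasing in $\ell$. Also, $\frac12(\phi_z+1)^2\ge\mu N\sigma_z^2$ implies $|\psi_z|\ge h$. Summing (5.3) over $y\in S$ and using Lemma 5.2,
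$$E^{x_0}[Z;\ Z\ge\mathfrak mR^\eta]\le|S|\big(2N^2R^{-\mu-\delta}+e^{-cN^3}\big)=o(\mathfrak m/N).$$
It follows that
$$P^{x_0}\Big(Z\ge\frac{c\,\mathfrak m}{4N}\Big)\ge\frac c{2NR^\eta}.$$
Take $\eta=\varepsilon/2$ and use (5.1). ∎

**Proof of Theorems 1.2 and 1.3:** Given the discrete path, $4\ell_y$ at a point of degree 4 is a sum of independent standard exponentials, one for each visit. Let $\lambda'<\lambda$. The probability that some such point has $\ell_y\ge\lambda N^2$ but fewer than $4\lambda'N^2$ visits is at most $CR^2e^{-c'N^2}$, for some $c'>0$. So Proposition 5.1 also holds with the condition $\ell_y\ge\lambda N^2$ replaced by at least $4\lambda N^2$ visits before leaving $D$.

Take $\varepsilon<1/2$. Run the walk until it has moved distance $R$ from its starting point, and repeat. At least $R^{2\varepsilon}/2$ of these stages are completed by the time it leaves $D(0,R^{1+2\varepsilon})$. By the strong Markov property, the probability that the event of Proposition 5.1 fails in all of them is at most $\exp(-R^\varepsilon/2)$. This is summable in $R$. Since $\varepsilon$ is arbitrary and $F$ is continuous,
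$$\liminf_{R\to\infty}\frac{\log|\Psi_R(\lambda)|}{\log R}\ge F(\lambda)\qquad\text{a.s., for }0<\lambda<\lambda_*.\tag{5.4}$$
By Lemma 9.1, $\log T_R/\log R\to2$ almost surely. So (4.3) and (5.4) imply (1.5) and (1.8).

For (1.6), the strictly concave function $b\mapsto2-\alpha b-\lambda_*/(g+b)$ attains its maximum 0 over $b\ge0$ only at
$$b_*=\frac{(2-\alpha g)^+}{2\alpha}.$$
Fix $\varepsilon>0$, and restrict the sum in (4.1) to points with $|\rho(y)/N-b_*|\ge\varepsilon$. Recall that $\rho(y)\ge-C\log N$. For some $\lambda<\lambda_*$ the restricted sum is at most a negative power of $R$. By (4.2), almost surely no such point belongs to $\Psi_R(\lambda)$ when $R$ is a large power of 2.

Let $R$ be the least power of 2 with $T_R\ge n$. Then $N\sim\frac12\log n$, and $V_n\in\Psi_R(\lambda)$ for large $n$ by (1.5). Thus $\rho(V_n)/\log n\to b_*/2$. ∎

**Proof of Corollary 1.5:** The upper bound follows from (4.1) and the Gaussian tail bound.

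Let $\lambda<\lambda_*$. Proposition 5.1 with $x_0=0$, (5.3), and the symmetry of $\phi^R$ give
$$P\big(\max\phi^R\ge\sqrt{2\lambda}\,N-1\big)\ge R^{-o(1)}.$$
All variances are at most $CN$. By Gaussian concentration, $\max\phi^R$ differs from its mean by more than $\varepsilon N$ with probability at most $2R^{-c\varepsilon^2}$. So the mean is at least $(\sqrt{2\lambda}-o(1))N$, and the lower bound follows. ∎

## 6. Second moment estimates

**Proof of Lemma 5.2:** By symmetry it suffices to treat the event $\psi_y\ge h$. Note that $e^{-h^2/2}=R^{-\mu+o(1)}$.

Divide $S\setminus\{y\}$ into $O(N)$ shells
$$S_r=\{z\in S:r/2<|z-y|\le r\},$$
where $r$ is a power of 2 with $R^\kappa\le r\le8c_0R$. Write $r=R^\theta$. Then $|S_r|\le CR^{2\theta-2\kappa}$.

Let $H_r$ be the average of $\phi$ with respect to the exit distribution from $D(y,2r)$ of the walk started at $y$. Let $v=\operatorname{Var}H_r$. Since $G_D(\cdot,x)$ is harmonic in $D(y,2r)$ for each exit point $x$, we have $\operatorname{Cov}(H_r,\phi_y)=v$. By (2.5), for $z\in S_r$,
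$$v=g\log(R/r)+O(1),\qquad\operatorname{Cov}(H_r,\phi_z)=v+O(1),\qquad\operatorname{Cov}(\phi_y,\phi_z)=v+O(1).\tag{6.1}$$
In particular $v\le C_2N$ for some $C_2$. By (5.2), $v/\sigma_y^2\le1-\theta+o(1)$.

Fix $\eta'>0$ and put $w_r=hv/\sigma_y+\eta'N$. Apply the exponential Chebyshev inequality to $h\psi_y+(\eta'/C_2)H_r$. This gives
$$P(\psi_y\ge h,\ H_r>w_r)\le\exp\Big(-\frac{h^2}2-\frac{\eta'^2N}{2C_2}\Big).\tag{6.2}$$

Now let $z\in S_r$. On the event $\{\psi_y\ge h,\ \psi_z\ge h,\ H_r\le w_r\}$,
$$h\psi_y+\frac h{\sigma_z}(\phi_z-H_r)\ge2h^2-\frac{hw_r}{\sigma_z}.$$
By (6.1), the left side has variance $h^2(2-v/\sigma_z^2)+O(1)$. So this event has probability at most
$$\exp\Big(-h^2+h^2v\Big[\frac1{\sigma_y\sigma_z}-\frac1{2\sigma_z^2}\Big]+C\eta'N+O(1)\Big)\le R^{-\mu-\mu\theta+C\eta'+o(1)}.\tag{6.3}$$
Here we used that the bracket is at most $1/(2\sigma_y^2)$. Since covariances are nonnegative, we also have
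$$P(\psi_y\ge h,\ \psi_z\le-h)\le e^{-h^2}=R^{-2\mu+o(1)}.\tag{6.4}$$

Let $\Omega=\{\psi_y\ge h,\ H_r\le w_r\text{ for all }r\}$. Sum (6.3) and (6.4) over $z$. Since $\mu<2$ and $\theta\le1$, we have $(2-\mu)\theta\le2-\mu$. Since $\mathfrak m\ge1$, the term $z=y$ is absorbed, and
$$E[\widetilde Z;\ \Omega]\le\mathfrak m\,R^{-\mu+C\eta'+o(1)}.$$
Choose $\eta'$ with $C\eta'\le\eta/2$. Markov's inequality on $\Omega$, together with (6.2) summed over the shells, proves the lemma. ∎

## 7. Approximate decoupling

**Proof of Lemma 3.3:** Suppose the conclusion fails for a sequence of configurations with $s\to\infty$. Along a subsequence we will find a bounded number of tubes satisfying (3.3), which is a contradiction. We pass to subsequences without comment. Put $\varepsilon'=\varepsilon/100$.

**Step 1. The limit of the walls.** List the large walls as $W_1,W_2,\dots$ in decreasing order of size. We may assume that $|W_i|/s$ converges for each $i$. The limits have sum at most $\Lambda$. So we can choose a fixed $J$, and $J'=J'(s)\to\infty$ slowly, with
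$$\sum_{J<i\le J'}|W_i|\le2\varepsilon's.$$
The walls with $i>J'$ have size at most $\Lambda s/J'=o(s)$.

Give resistance zero to the open edges bordering $W_i$ for $J<i\le J'$. Write $\mathcal R'$ for the resulting effective resistance. There are at most $8\varepsilon's$ such edges, and an acyclic unit flow carries at most 1 through each. Hence
$$\mathcal R'(0,\partial)\ge(1-8\varepsilon')s.\tag{7.1}$$

Each wall $W_i$ is traversed by a closed dual path of length at most $2|W_i|$. By the Arzelà–Ascoli theorem we may assume that, for each $i\le J$, the set $W_i/s$ either escapes to infinity or converges to a Lipschitz curve. These curves have total length at most $2\Lambda$.

Place a mass $1/s$ at $f/s$ for the center $f$ of each face of each large wall. We may assume that these measures converge vaguely to a measure $\nu$, of mass at most $\Lambda$.

Let $\Gamma$ be the union of the limit curves, the origin, and finitely many atoms of $\nu$. We choose these atoms so that the atoms outside $\Gamma$ have total mass less than $\varepsilon'$.

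**Step 2. Crossing the complement of $\Gamma$.** Let $O$ be a connected component of $\mathbb R^2\setminus\Gamma$. Suppose that $x,y$ lie in the open cluster of 0 in $\mathbb G_s$, and that $x/s\to\bar x\in O$ and $y/s\to\bar y\in O$. We claim that
$$\mathcal R'(x,y)\le8\big(\nu\{\bar x\}+\nu\{\bar y\}\big)s+o(s).\tag{7.2}$$
If $O$ is unbounded, the same holds with $y=\partial$ and without the term $\nu\{\bar y\}$.

Join $\bar x$ to $\bar y$ by a polygonal line in $O$ with at least one intermediate vertex. Move the endpoints to $x/s$ and $y/s$. Move the intermediate vertices independently and uniformly in small fixed discs. If $y=\partial$, end instead with a radial ray from a distant intermediate vertex. Multiply by $s$, and approximate by a lattice path $\gamma$. Then $\gamma/s$ stays at a positive distance from $\Gamma$, and (2.9) holds with $C_1$ independent of $s$.

We estimate the terms of (2.8).

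- The walls that are not large contribute $o(s)$.
- A wall with $i\le J$ is either never touched, or escapes to infinity and is touched with probability $o(1)$.
- The walls with $J<i\le J'$ are omitted.
- Fix $\eta>0$. A wall with $i>J'$ at distance at least $\eta s$ from $x$ and $y$ is touched with probability $o(1)$, uniformly in $i$.
- The remaining walls have total size at most $s$ times the $\nu$-mass of the closed $2\eta$-neighborhoods of $\bar x$ and $\bar y$, plus $o(s)$.

Since $\Sigma\le\Lambda s$, letting $\eta\to0$ proves (7.2).

**Step 3. Covering $\Gamma$.** Fix a large integer $k$, and then a small $\delta>0$. The squares of the grid $\delta\mathbb Z^2$ are called *cells*. A cell is *active* if its closure meets $\Gamma$. For small $\delta$ there are at most $C\Lambda/\delta$ active cells.

Group the cells into *blocks* of $k\times k$ cells. At most $C\Lambda/(k\delta)$ blocks meet $\Gamma$. By averaging over the $k$ diagonal shifts of the blocks, we may arrange that at most $C\Lambda/(k\delta)$ active cells are within three cells of the boundary of their block.

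A block is *flat* if the part of $\Gamma$ in its closure lies within vertical distance $\delta/k$ of a line of slope in $[-1,1]$, or if this is true after exchanging the coordinates. By Lemma 9.2 there are $o(1/\delta)$ blocks that are not flat. We take $\delta$ so small that they contain at most $1/(k\delta)$ cells.

In a flat block, say of the first kind, consider the closed strip of vertical half-width $2\delta/k$ about its line. Take a column of cells of the block that contains an active cell. Suppose the part of the strip over this column lies strictly between the top and the bottom of the block. Then replace the active cells of the column by this parallelogram. Otherwise keep them; they are then within three cells of the boundary of the block. Keep also the active cells of the blocks that are not flat.

We now have at most $C\Lambda/(k\delta)$ cells and at most $C\Lambda/\delta$ parallelograms. They have disjoint interiors and cover a neighborhood of $\Gamma$. The long sides of the parallelograms do not meet $\Gamma$.

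Multiply by $s$ and pass to lattice points, taking the cells and columns half-open. For large $s$ we obtain a fixed number of disjoint tubes in $D(0,m)$. Those coming from parallelograms are called *thin*. They have width $\delta s+O(1)$ and thickness $4\delta s/k+O(1)$. The origin is a corner of an active cell, so it is a boundary vertex of the tube that contains it.

**Step 4. A route from 0 to $\partial$.** A *node* is either a component of one of the tubes, or a single vertex of $\mathbb G_s$ outside all the tubes. For a single vertex we put $r=0$.

A node is *exposed* if it is a single vertex outside the tubes, or a component of a thin tube that meets its rim. Each exposed node is given an *anchor*: the vertex itself in the first case, and one of its rim vertices in the second.

There is a fixed $\eta>0$ such that every anchor $x\ne\partial$ has $\operatorname{dist}(x/s,\Gamma)\ge\eta$. *Label* an exposed node by the component of $\mathbb R^2\setminus\Gamma$ containing $x/s$. Label $\partial$ by the unbounded component. The number of labels is bounded independently of $s$.

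In a flat block, the parts on the two sides of the strip are convex and disjoint from $\Gamma$. So at most two labels occur among the components of the thin tubes of any one block.

Let each unexposed node form a *class* by itself, and let all exposed nodes with the same label form one class. Take an open path from 0 to $\partial$. Whenever it enters a class, skip to its last vertex in that class. This yields distinct classes $\mathfrak C_1,\dots,\mathfrak C_l$ and vertices $x_i,y_i\in\mathfrak C_i$ with
$$x_1=0,\qquad y_l=\partial,\qquad y_i\sim x_{i+1}.$$
Each $x_i$ or $y_i$ that lies in a tube is a boundary vertex of that tube. Call the nodes containing these vertices *used*. By the triangle inequality,
$$\mathcal R'(0,\partial)\le l+\sum_{i=1}^l\mathcal R'(x_i,y_i).\tag{7.3}$$

If $x_i$ and $y_i$ lie in one node $\mathfrak c$, then $\mathcal R'(x_i,y_i)\le r(\mathfrak c)$. Otherwise they lie in exposed nodes $\mathfrak c,\mathfrak c'$ with the same label. In that case $\mathcal R'(x_i,y_i)$ is at most $r(\mathfrak c)+r(\mathfrak c')$ plus the $\mathcal R'$-distance between the two anchors.

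These anchors lie in the open cluster of 0. Those other than $\partial$ are within distance $O(s)$ of the origin. For the unbounded label this is because $x_l$ is the origin or a neighbor of a vertex in another class. We may therefore assume that the rescaled anchors converge, and apply (7.2) to each of the boundedly many pairs. Different pairs have different labels, so each atom of $\nu$ outside $\Gamma$ is counted at most twice. The anchor distances thus add up to at most $16\varepsilon's+o(s)$.

Each used unexposed node contains a boundary vertex of a tube coming from a cell, or a vertex in an end of a thin tube. Hence $l\le C\Lambda s/k+O(1)$. Combining these bounds with (7.1) and (7.3),
$$\sum_{\mathfrak c\text{ used}}r(\mathfrak c)\ge\Big(1-24\varepsilon'-\frac{C\Lambda}k-o(1)\Big)s.\tag{7.4}$$

Choose $Z_i=A_{U(i)}$ for the tubes coming from cells, and for the thin tubes that contain a used exposed node. Choose $Z_i=B_{U(i)}$ for the other thin tubes. Then $\sum Z_i$ is at least the left side of (7.4).

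Each label has at most two used nodes, so each flat block has at most four thin tubes of type $A$. In all there are at most $C\Lambda/(k\delta)$ tubes of type $A$, each of cost at most $C\delta s$. There are at most $C\Lambda/\delta$ tubes of type $B$, each of cost at most $C\delta s/k$. The total cost is at most $C\Lambda s/k$. For $k$ large this proves (3.3). ∎

## 8. The two phases

Theorem 1.4 follows from bounds on $\alpha$ and $g$.

**Lemma 8.1.** *We have $\zeta/8\le\alpha\le\log(1/(pq))$.*

**Proof of Lemma 8.1:** The lower bound was noted after (3.1). For the upper bound let $U$ be a $k\times k$ square. Open the path that passes through all its vertices row by row, in alternating directions, and close the other $(k-1)^2$ edges. This has probability at least $(pq)^{k^2}$, and it gives $A_U=k^2-1$. Apply (3.2) and let $k\to\infty$. ∎

**Lemma 8.2.** *We have $2\pi g\ge1$. If $q<1/3$, then*
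$$2\pi g\le\beta(q):=1+4q+\frac{48q^2}{1-3q}.\tag{8.1}$$

**Proof of Lemma 8.2:** The lower bound follows from (2.3) and Rayleigh's principle.

For the upper bound let $r=R^{1/2}$, and let $\mathcal R_R$ be the resistance in $\mathcal C$ between $D(0,r)$ and $D(0,R)^c$. Fix $y\in\mathcal C$. By (2.1), for large $R$ we have $a(\cdot,y)\le t_1$ on $D(0,r)$ and $a(\cdot,y)\ge t_2$ outside $D(0,R)$, where $t_2-t_1=g\log(R/r)-O(1)$. Truncate $a(\cdot,y)$ at the levels $t_1$ and $t_2$. Summation by parts shows that the truncated function has energy at most $t_2-t_1$. By Dirichlet's principle,
$$\mathcal R_R\ge g\log(R/r)-O(1)\qquad\text{for all large }R,\text{ a.s.}\tag{8.2}$$

We now construct a flow. Identify the plane with $\mathbb C$, and unit squares with their centers. Let $\chi(f)$ be the barycenter of the cluster of the square $f$, as in (2.7), and put $\xi(f)=\chi(f)-f$.

Let $\Omega_R$ be the event that all such clusters meeting $D(0,2R)$ have size at most $\log^2R$, and that no finite open cluster crosses $D(0,R)\setminus D(0,r)$. Almost surely $\Omega_R$ holds for all large $R$.

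On $\Omega_R$, consider an oriented edge $e$ with an endpoint $x$ in this annulus. If $f$ and $f'$ are the squares to its left and right, define
$$j(e)=\frac1{2\pi}\arg\frac{\chi(f)}{\chi(f')}=\frac{\langle n_x,\chi(f)-\chi(f')\rangle}{2\pi|x|}+O\Big(\frac{\log^4R}{|x|^2}\Big),\qquad n_x=\frac{ix}{|x|}.$$
This flow vanishes on closed edges, has no divergence in the annulus, and has total flux 1. Finite open clusters carry no net flux, so its energy is at least $\mathcal R_R$.

Let $e_1,e_2$ be the coordinate vectors. For any unit vector $n$, stationarity and the symmetries of the lattice give
$$\sum_{i=1}^2\mathbb E\langle n,\ e_i+\xi(f+e_i)-\xi(f)\rangle^2\le1+8\,\mathbb E\langle n,\xi\rangle^2=1+4\,\mathbb E|\xi|^2.$$
Summing over the annulus,
$$\mathbb E[\mathcal R_R;\Omega_R]\le\frac{1+4\,\mathbb E|\xi|^2+o(1)}{2\pi}\log(R/r).$$
By (8.2) and Fatou's lemma, $2\pi g\le1+4\,\mathbb E|\xi|^2$.

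It remains to bound $\mathbb E|\xi|^2$. Let $W$ be the cluster of $f$. By translation invariance, $f$ is uniformly distributed in $W$ given the shape of $W$. Therefore
$$\mathbb E|\xi|^2=\mathbb E\Big[\frac1{2|W|}\sum_{f'\in W}|f'-f|^2\Big].$$
Each $f'\neq f$ in $W$ is the end of a self-avoiding dual path from $f$ that crosses only closed edges. If the path has $n$ steps, then $|W|\ge n+1$.

There are $4\cdot3^{n-1}$ non-backtracking paths of length $n$. For a uniformly chosen one, steps $i$ apart have expected inner product $3^{-i}$, so the mean square displacement is at most $2n$. Treating $n=1$ exactly,
$$\mathbb E|\xi|^2\le q+\sum_{n\ge2}4\cdot3^{n-1}q^n=q+\frac{12q^2}{1-3q}.$$
This proves (8.1). ∎

**Proof of Theorem 1.4:** As $q\to0$ we have $\alpha\ge\frac18\log(1/(16q))\to\infty$, while $g\ge1/2\pi$. This proves the first assertion.

For the second, by Lemmas 8.1 and 8.2 it suffices to check that $\beta(q)\log(1/(pq))<4\pi$ for $10^{-5}\le q\le0.2$. The first factor increases with $q$ and the second decreases. Evaluating them at the appropriate endpoints gives the following upper bounds.

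| Range of $q$ | $\beta(q)$ | $\log(1/(pq))$ | Product |
|---|---|---|---|
| $[10^{-5},0.01]$ | 1.05 | 11.52 | 12.10 |
| $[0.01,0.1]$ | 2.09 | 4.62 | 9.66 |
| $[0.1,0.17]$ | 4.52 | 2.41 | 10.90 |
| $[0.17,0.19]$ | 5.80 | 1.96 | 11.37 |
| $[0.19,0.2]$ | 6.60 | 1.88 | 12.41 |

Each product is less than $4\pi=12.56\ldots$ ∎

## 9. Appendix

**Lemma 9.1.** *Almost surely, $\log T_R/\log R\to2$.*

**Proof of Lemma 9.1:** By (2.3) and Lemma 4.1(1),
$$E^0T_R\le4\sum_yG_{D(0,R)}(y,y)\le CR^2\log R.$$
So $P^0(T_R>R^{2+\varepsilon})\le CR^{-\varepsilon}\log R$.

The Carne–Varopoulos bound [15, Chapter 13] gives $P^0(X_n=y)\le4e^{-|y|^2/2n}$. Hence $P^0(T_R\le R^{2-\varepsilon})\le CR^4e^{-R^\varepsilon/2}$.

Apply Borel–Cantelli along powers of 2, and use monotonicity in $R$. ∎

**Lemma 9.2.** *Let $\Gamma\subset\mathbb R^2$ be a finite union of points and Lipschitz curves of finite length, and fix $k$. As $\delta\to0$, the number of blocks of side $k\delta$ that are not flat is $o(1/\delta)$, uniformly in the position of the grid.*

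**Proof of Lemma 9.2:** The set $\Gamma$ has finitely many connected components. For small $\delta$, a block that meets an isolated point of $\Gamma$ is flat, so we may discard such points. Let $\mathcal H^1$ denote length. For all small $r$ and all $z\in\Gamma$, connectedness gives
$$\mathcal H^1\big(\Gamma\cap B(z,r)\big)\ge r.\tag{9.1}$$

Since $\Gamma$ is rectifiable, it has an approximate tangent line at $\mathcal H^1$-almost every point $x$ [18, Theorem 15.19]. That is, the part of $\Gamma\cap B(x,r)$ outside any fixed double cone about this line has length $o(r)$.

Suppose $z\in\Gamma$ has $|z-x|=r$ and is at distance more than $2\theta r$ from the line, where $0<\theta<1/2$. Then $B(z,\theta r)$ lies outside a fixed such cone, and by (9.1) it contains length at least $\theta r$. This is impossible for small $r$. So for almost every $x$, the whole of $\Gamma\cap B(x,r)$ lies within distance $o(r)$ of a line.

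Let $\Gamma_\delta$ be the set of $x\in\Gamma$ for which $\Gamma\cap B(x,5k\delta)$ does not lie within distance $\delta/(2k)$ of any line. By dominated convergence, $\mathcal H^1(\Gamma_\delta)\to0$.

If a block is not flat, every point of $\Gamma$ within distance $k\delta$ of it belongs to $\Gamma_\delta$. By (9.1) these points have length at least $k\delta$. The $k\delta$-neighborhoods of the blocks have bounded overlap. So the number of blocks that are not flat is at most $C\mathcal H^1(\Gamma_\delta)/(k\delta)=o(1/\delta)$. ∎
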